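\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\PP}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\RP}{\mathrm{RP}}
\newcommand{\SAT}{\mathrm{SAT}}
\newcommand{\CND}{\mathit{CND}}
\newcommand{\FPall}{\mathrm{FP}^{\mathrm{NP}}}
\newcommand{\FPpar}{\mathrm{FP}^{\mathrm{NP}}_{\parallel}}
\newcommand{\FPlog}{\mathrm{FP}^{\mathrm{NP}[\log]}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}

\def\le{\leqslant}
\def\ge{\geqslant}

\title{Parallel Queries to NP Revisited}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We settle the central problem of [H.~Buhrman, L.~Fortnow, and
L.~Torenvliet, Six Hypotheses in Search of a Theorem, 1997].
Let $\FPpar$ be the class of functions computable in polynomial time
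with non-adaptive queries to an NP oracle, and let $\FPlog$ be the
class of functions computable in polynomial time with $O(\log n)$
adaptive queries. We prove that $\FPpar=\FPlog$ implies $\PP=\NP$.
The same conclusion holds if SAT is $O(\log n)$-membership comparable,
if SAT is truth-table reducible to a P-selective set, or if SAT is
disjunctively reducible to a sparse set. These four hypotheses were
known to imply $\NP=\RP$. The result on sparse sets extends to
threshold reductions with polynomially bounded weights.
\end{abstract}

\section{Introduction}

In the 1980s Krentel~\cite{krentel} proposed to measure the difficulty
of a function by the number of queries to an NP oracle needed to
compute it in polynomial time. Three classes of functions arise in
this way. In $\FPall$ the queries are unrestricted. In $\FPpar$ they
are \emph{parallel}: all of them are prepared before any is answered.
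In $\FPlog$ they may depend on earlier answers, but there are only
$O(\log n)$ of them on inputs of length $n$. We have
$$
\FPlog\subset\FPpar\subset\FPall,
$$
and Krentel proved that the outer two classes differ unless
$\PP=\NP$. For functions with values $0$ and $1$ the first two classes
coincide~\cite{hem}. Whether $\PP\ne\NP$ separates them for general
functions is an old question~\cite{selman94,jt,bft}.

The question belongs to a family of problems about computing partial
information on SAT, the set of satisfiable Boolean formulas. Let
$\chi_B$ denote the characteristic function of a set $B$. Call an
integer function $k(n)\ge1$ \emph{admissible} if it is non-decreasing,
polynomially bounded and computable in time polynomial in $n$. A set
$B$ is \emph{$k$-membership comparable}, or just
\emph{$k$-comparable}, if some polynomial time algorithm, given $1^n$
and strings $x_1,\dots,x_{k(n)}$ of length at most $n$, prints a string
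of $k(n)$ bits that is \emph{different} from the characteristic vector
$$
\chi_B(x_1)\dots\chi_B(x_{k(n)}).
$$
We call this algorithm a \emph{comparator}. (Such sets are also known
as approximable sets, see~\cite{bks,ogihara}.) A set $B$ is
\emph{P-selective}~\cite{selman79} if a polynomial time algorithm
chooses one of any two given strings so that the chosen string is in
$B$ whenever at least one of the two is. A \emph{truth-table reduction}
is a polynomial time reduction with parallel queries.

Buhrman, Fortnow and Torenvliet~\cite{bft} collected the following six
hypotheses.

\begin{itemize}
\item[(a)] $\PP=\NP$.
\item[(b)] SAT is truth-table reducible to a P-selective set.
\item[(c)] SAT is truth-table reducible to a set that is
$k$-comparable for a constant~$k$.
\item[(d)] $\FPpar=\FPlog$.
\item[(e)] SAT is $k$-comparable for some admissible $k(n)=O(\log n)$.
\item[(f)] Some polynomial time algorithm decides satisfiability
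correctly on all formulas with at most one satisfying assignment.
\end{itemize}

The known implications form the chain
$$
\text{(a)}\Rightarrow\text{(b)}\Rightarrow\text{(c)}\Rightarrow
\text{(d)}\Leftrightarrow\text{(e)}\Rightarrow\text{(f)}
\Rightarrow \NP=\RP .
$$
The last arrow is the theorem of Valiant and Vazirani~\cite{vv}.
Beigel~\cite{beigel}, Toda~\cite{toda} and Selman~\cite{selman94} used
it to derive $\NP=\RP$ from (b) and from (d). The implication
(e)$\Rightarrow$(f) is due to Sivakumar~\cite{siv}, and
(e)$\Rightarrow$(d) to Arvind and Tor\'an~\cite{at}.

The problem is to return from any of (b)--(e) to (a). The strongest
earlier results in this direction known to us are of two kinds. Jenner
and Tor\'an~\cite{jt} deduced from (d) a deterministic algorithm for
SAT with running time $2^{n^{O(1/\log\log n)}}$. Agrawal and
Arvind~\cite{aa}, Beigel, Kummer and Stephan~\cite{bks}, and
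Ogihara~\cite{ogihara} obtained $\PP=\NP$ from stronger hypotheses,
such as (b) with $n^{1-\varepsilon}$ queries or (e) with
$k(n)\le(1-\varepsilon)\log_2 n$.

A similar gap appears for \emph{sparse} sets, those having
polynomially many strings of each length. If SAT is reducible to a
sparse set, then $\PP=\NP$, provided the reduction is
many-one~\cite{mahaney}, makes a bounded number of queries~\cite{ow},
or is conjunctive~\cite{ten}. For \emph{disjunctive} reductions, which
accept when at least one query belongs to the set, the question was
left open. In this case Cai, Naik and Sivakumar~\cite{cns} obtained
$\NP=\RP$, and Arvind and Tor\'an~\cite{at} obtained (d).

We close both gaps. By Theorems~\ref{th-main} and~\ref{th-five} below,
the chain becomes
$$
\text{(a)}\Leftrightarrow\text{(b)}\Leftrightarrow\text{(c)}
\Leftrightarrow\text{(d)}\Leftrightarrow\text{(e)}\Rightarrow\text{(f)}.
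$$
No relativizing argument can reverse the remaining arrow, since Beigel,
Buhrman and Fortnow~\cite{bbf} built an oracle for which (f) is true
and (a) is false. Theorem~\ref{th-sparse} gives $\PP=\NP$ for
disjunctive, and even threshold, reductions to sparse sets.
Theorem~\ref{th-more} contains two more applications, to Krentel's
hierarchy of query classes and to time-bounded Kolmogorov complexity.

The plan of the proof has a parallel in computability theory.
Vereshchagin~\cite{ver} bounds the complexity, relative to $0'$, of an
infinite sequence whose prefixes lie in an enumerable set of small
width. The union of all infinite paths in that set is too complicated
for the oracle $0'$. So he replaces it by the \emph{largest acceptable}
set, for a suitable notion of acceptability. By maximality this set
absorbs all the paths, and yet the oracle can compute it. Small width
then gives each path a short name.

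Our treatment of the set of satisfying assignments is similar. The
acceptable sets will be the affine subspaces spanned by satisfying
assignments. The largest of them absorbs all the assignments, and yet
parallel queries suffice to compute it. A comparator confines the
prefixes of its code to a set of polynomial width. One further step has
no counterpart in~\cite{ver}: a short list of candidates for this
subspace lets us choose deterministically a linear equation of the kind
that Valiant and Vazirani choose at random.

\section{Theorems and proofs}

\begin{theorem}\label{th-main}
There is a polynomial $p$ with the following property. If $k$ is
admissible and $\SAT$ is $k$-comparable, then satisfiability of
formulas of length $n$ is decidable in deterministic time
$2^{O(k(p(n)))}\,n^{O(1)}$. In particular, \textup{(e)} implies
$\PP=\NP$.
\end{theorem}

\begin{proof}
We write $l(x)$ for the length of a string $x$ and $x_{1:i}$ for its
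prefix of length $i$. The strings $x0$ and $x1$ are the \emph{children}
of $x$. The \emph{width} of a set of strings is the maximal number of
its elements of the same length. Strings of length $i$ are identified
with vectors in $\F^i$, and $\langle r,x\rangle$ is the inner product
modulo~2.

Let $D(u,v)$ be a Boolean circuit whose inputs are split into two
groups, where $u$ consists of $m\ge1$ bits. Circuits are encoded by
strings so that $l(D)\ge m$. Say that $D$ \emph{describes} a string
$z\in\{0,1\}^m$ if
$$
\{u\mid \exists v\ D(u,v)=1\}=\{z\}.
$$
There may be many $v$ with $D(z,v)=1$. A \emph{lister} is a
deterministic algorithm that, on every such circuit $D$, halts and
prints a list of strings. If $D$ describes a string, that string must
be on the list. Otherwise the list is arbitrary. Time bounds for
listers refer to all circuits.

The argument splits into two lemmas, in which $p_0$ and $p_1$ are fixed
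non-decreasing polynomials.

\begin{lemma}[from a comparator to a lister]\label{l-trim}
If $k$ is admissible and $\SAT$ is $k$-comparable, then there is a
lister with running time $2^{O(k(p_0(N)))}N^{O(1)}$ on circuits of
length $N$.
\end{lemma}

\begin{lemma}[from a lister to a satisfying assignment]\label{l-hull}
Suppose that some lister runs in time $t(N)$, where $t$ is
non-decreasing and $t(N)\ge N$. Then satisfiability of formulas of
length $n$ is decidable in deterministic time $t(p_1(n))^{O(1)}$.
\end{lemma}

Together they give the theorem with $p(n)=p_0(p_1(n))$.

Lemma~\ref{l-hull} is the new ingredient. For logarithmic $k$,
Lemma~\ref{l-trim} is essentially contained in~\cite{siv,at}, where
algebraic decoding is used; we give an elementary proof. Both lemmas
rely on the following instance of the standard method of conditional
expectations.

\begin{lemma}\label{l-avoid}
Given linear subspaces $W_1,\dots,W_L$ of $\F^d$, each presented by a
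system of equations, one can find in polynomial time a vector that
belongs to at most $\sum_j 2^{-\operatorname{codim}W_j}$ of them.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l-avoid}]
This sum is the expected number of indices $j$ such that $W_j$ contains
a uniformly random vector. Fix the coordinates of the vector one by
one, each time choosing a value that does not increase the conditional
expectation. The conditional probability of belonging to $W_j$ is
computed exactly by Gaussian elimination.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l-trim}]
We begin with a fact about linear hashing.
\begin{quote}
Given $k\ge1$ and a set $Y\subset\F^i$ with at least $4^k$ elements,
one can find in polynomial time a $k\times i$ matrix $R$ such that
$\{Rx\mid x\in Y\}=\F^k$.
\end{quote}
Put $w=|Y|$ and $K=2^k$. For each ordered pair of distinct
$x,x'\in Y$, the matrices $R$ with $Rx=Rx'$ form a subspace of
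codimension $k$. Lemma~\ref{l-avoid} yields a matrix $R$ for which
$Rx=Rx'$ holds for at most $w(w-1)/K$ of these pairs. Let $w_b$ be the
number of $x\in Y$ with $Rx=b$. If some $w_b$ is zero, then by the
Cauchy--Schwarz inequality
$$
\frac{w^2}{K-1}\le\sum_b w_b^2\le w+\frac{w(w-1)}{K}.
$$
This simplifies to $w\le(K-1)^2$, contrary to $w\ge K^2$. The fact
follows.

Now let a circuit $D(u,v)$ of length $N$ be given, with $m$ bits in
$u$. For $1\le i\le m$ and $r\in\F^i$, the Cook--Levin construction
gives in polynomial time a formula $\psi_r$ that is satisfiable if and
only if
$$
\exists u,v\ \bigl(D(u,v)=1\text{ and }\langle r,u_{1:i}\rangle=1\bigr).
$$
Let $p_0(N)$ bound the lengths of all these formulas. If $D$ describes
$z$, then
\begin{equation}\label{eq-psi}
\chi_{\SAT}(\psi_r)=\langle r,z_{1:i}\rangle .
\end{equation}

Put $k=k(p_0(N))$. We build a set of width less than $4^k$, level by
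level. The level $T_0$ consists of the empty string. To obtain $T_i$,
let $Y$ be the set of all children of strings in $T_{i-1}$, and trim it
as follows for as long as $|Y|\ge4^k$.
\begin{enumerate}
\item[(1)] Find a matrix $R$ that maps $Y$ onto $\F^k$. Let
$r_1,\dots,r_k$ be its rows.
\item[(2)] Run the comparator on $1^{p_0(N)}$ and
$\psi_{r_1},\dots,\psi_{r_k}$. Let $b$ be its answer.
\item[(3)] Delete from $Y$ all $x$ with $Rx=b$.
\end{enumerate}
What remains of $Y$ is $T_i$. The lister prints $T_m$.

Since $R$ maps $Y$ onto $\F^k$, every pass deletes at least one string,
whatever $D$ is. So each level takes at most $2\cdot4^k$ passes, and
the total time is $2^{O(k)}N^{O(1)}$. If $D$ describes $z$, then
by~\eqref{eq-psi} the characteristic vector of the formulas in (2)
equals $Rz_{1:i}$. Hence $b\ne Rz_{1:i}$, and $z_{1:i}$ is never
deleted. By induction on $i$ we get $z\in T_m$.
\end{proof}

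\begin{proof}[Proof of Lemma~\ref{l-hull}]
Let $\varphi$ be a formula of length $n$ with $s\ge1$ variables. One
would like to apply the lister to a description of a satisfying
assignment. But $\varphi$ itself describes an assignment only if that
assignment is unique. The lexicographically first assignment does not
help either, because being first is a universal condition, and a
description has only an existential quantifier. We will describe a set
that contains all the assignments.

A \emph{flat} is a non-empty affine subspace of $\F^s$. The linear
equations $\langle a,x\rangle=b$ that hold everywhere on a flat form a
vector space of dimension at most $s$. Write its basis in reduced row
echelon form, and add zero rows to get an $s\times(s+1)$ matrix. This
matrix, viewed as a string, is the \emph{code} of the flat. Each flat
has exactly one code. Gaussian elimination computes it from any set of
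points that spans the flat.

Let $U\subset\F^s$ be a linear subspace given by at most $s$ equations,
and let
$$
X_U=\{x\in U\mid\varphi(x)=1\}.
$$
Call a flat \emph{acceptable} if it is the affine span of some points
of $X_U$. If $X_U$ is non-empty, there is a largest acceptable flat,
namely the affine span $H_U$ of the whole of $X_U$. We have
$X_U\subset H_U\subset U$. Every other acceptable flat is a proper
subset of $H_U$, and so has a smaller dimension. Thus \emph{$H_U$ is
the only acceptable flat of its dimension}.

For $d=0,\dots,s$ construct a circuit $D_{U,d}(u,v)$ that reads $v$ as
a tuple of points $x_0,\dots,x_d\in\F^s$ and checks three conditions:
all the points belong to $X_U$, they are affinely independent, and $u$
is the code of their affine span. These circuits are constructed in
polynomial time, and their lengths are bounded by a polynomial
$p_1(n)\ge n$ that does not depend on $U$ and $d$. By the previous
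paragraph,
\begin{equation}\label{eq-desc}
\text{if $X_U\ne\emptyset$ and $d=\dim H_U$, then $D_{U,d}$ describes
the code of $H_U$.}
\end{equation}
(The dimension plays here the role of the count in the census
technique, see~\cite{hem}.)

The algorithm starts with $U=\F^s$ and repeats the following round.
\begin{enumerate}
\item[(1)] Run the lister on $D_{U,0},\dots,D_{U,s}$. Keep only those
printed strings that are codes of flats included in $U$. Let
$H_1,\dots,H_L$ be these flats. Call $H_j$ \emph{small} if
$|H_j|\le L$, and \emph{large} otherwise.
\item[(2)] Evaluate $\varphi$ at all points of all small flats. If a
satisfying assignment is found, answer ``satisfiable'' and stop.
\item[(3)] If there are no large flats, answer ``unsatisfiable'' and
stop.
\item[(4)] Find $a\in\F^s$ such that the function
$x\mapsto\langle a,x\rangle$ is non-constant on every large flat.
Replace $U$ by $\{x\in U\mid\langle a,x\rangle=0\}$.
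\end{enumerate}

Here is how to perform step (4). The vectors $a$ for which
$\langle a,x\rangle$ is constant on $H_j$ form a linear subspace $W_j$
of codimension $\dim H_j$. For a large flat,
$$
2^{-\operatorname{codim}W_j}=1/|H_j|<1/L .
$$
The sum of these numbers over all large flats is less than 1. So
Lemma~\ref{l-avoid} finds a vector $a$ outside all the corresponding
subspaces $W_j$.

At step (4) there is at least one large flat, and it lies in $U$. Hence
$\langle a,x\rangle$ is non-constant on $U$, and the dimension of $U$
drops by one. Therefore the algorithm stops after at most $s+1$ rounds,
and $U$ is always given by at most $s$ equations. In each round
$L\le(s+1)\,t(p_1(n))$, and step (2) examines at most $L^2$ points.
This proves the time bound.

The answer ``satisfiable'' is always correct. Suppose that $\varphi$ is
satisfiable, so that $X_U\ne\emptyset$ in the first round. Consider any
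round that begins with $X_U\ne\emptyset$. By~\eqref{eq-desc} the flat
$H_U$ is among $H_1,\dots,H_L$.

\emph{Case 1: $H_U$ is small.} As $X_U\subset H_U$, step (2) finds a
satisfying assignment.

\emph{Case 2: $H_U$ is large.} Then the algorithm does not stop at step
(3). Unless it has already succeeded at step (2), it chooses a function
$\langle a,x\rangle$ that is non-constant on $H_U$. A linear function
that is constant on a set is constant on its affine span, so
$\langle a,x\rangle$ is non-constant on $X_U$ too. The field has only
two elements, hence $\langle a,x\rangle=0$ for some $x\in X_U$. Thus
the next round again begins with $X_U\ne\emptyset$.

So the algorithm never calls a satisfiable formula unsatisfiable.
\end{proof}

This completes the proof of Theorem~\ref{th-main}.
\end{proof}

\begin{remark}
The comparator is used only as a black box. For admissible
$k(n)=O(\log n)$ we have therefore constructed a deterministic
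polynomial time Turing reduction from SAT to the task of excluding one
characteristic vector of $k(n)$ formulas. It works whichever wrong
vectors the oracle chooses to exclude.
\end{remark}

\begin{theorem}\label{th-five}
The hypotheses \textup{(a)--(e)} are equivalent.
\end{theorem}

\begin{proof}
Theorem~\ref{th-main} gives (e)$\Rightarrow$(a). The other implications
are known (see~\cite{bft}), and we include the short arguments.

Clearly (a) implies (b) and (d). A P-selective set $B$ is 2-comparable:
if $x$ is chosen from the pair $x,y$, we may exclude the case
$x\notin B$, $y\in B$. So (b) implies (c). We are left with deriving
(e) from (c) and from (d). We claim that under either hypothesis one
can print, in polynomial time, a list containing the characteristic
vector of any given tuple of formulas.

Under (d) this vector is computable with logarithmically many queries.
Run that computation, within its time bound, with all possible
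sequences of answers.

Under (c), let $y_1,\dots,y_m$ be all the queries that the reduction
makes to the $k$-comparable set $B$ on the given formulas. Run the
comparator for $B$ on every $k$ of them. Let $V_i$ be the set of
vectors in $\{0,1\}^i$ that differ from the comparator's answer on
every $k$-element subset of $\{1,\dots,i\}$. By the Sauer--Shelah
lemma, $|V_i|\le(i+1)^{k-1}$. Each element of $V_i$ is a child of an
element of $V_{i-1}$, so $V_m$ can be computed in polynomial time. It
contains $\chi_B(y_1)\dots\chi_B(y_m)$. Evaluating the reduction on
each element of $V_m$ gives the required list.

For $j$ formulas of length at most $n$ the list has size polynomial in
$j$ and $n$. If $j=c\lceil\log_2(n+2)\rceil$ with a large enough
constant $c$, this size is less than $2^j$. A comparator for SAT prints
the first $j$-bit string that is missing from the list.
\end{proof}

We turn to sparse sets. For disjunctive reductions one could combine
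Theorem~\ref{th-five} with the result of~\cite{at} quoted in the
introduction. A direct use of Lemma~\ref{l-hull} gives more. A
\emph{threshold reduction} of SAT to a set $S$ is a polynomial time
algorithm that maps a formula $\psi$ to strings $y_1,\dots,y_j$ and
signed integers $c_0,\dots,c_j$, written in unary, such that
\begin{equation}\label{eq-thr}
\psi\in\SAT\iff c_0+c_1\chi_S(y_1)+\dots+c_j\chi_S(y_j)>0 .
\end{equation}
Many-one, conjunctive, disjunctive and majority reductions are all of
this form.

\begin{theorem}\label{th-sparse}
If $\SAT$ has a threshold reduction to a sparse set, then $\PP=\NP$.
\end{theorem}

\begin{proof}
By Lemma~\ref{l-hull} it suffices to construct a polynomial time
lister. As in~\cite{cns}, we apply the reduction to questions about an
error-correcting encoding of the unknown string. The answers will be
analyzed by two standard tools, the averaging argument for threshold
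gates~\cite{hmpst} and the Johnson bound.

We may assume that the queries $y_1,\dots,y_j$ are distinct. Double all
the coefficients and then subtract 1 from $c_0$. Now the sum
in~\eqref{eq-thr} is at least $1$ for satisfiable formulas and at most
$-1$ for the others. An \emph{index} is a string or a special symbol
$*$. Let $c_*(\psi)=c_0$. For a string $y$ let $c_y(\psi)$ be the
coefficient of $\chi_S(y)$, which is zero if $y$ is not queried.

Let a circuit $D(u,v)$ of length $N$ be given, with $m$ bits in $u$,
and define the formulas $\psi_r$ as in the proof of Lemma~\ref{l-trim}.
Let $S_0$ consist of $*$ and all strings of $S$ that are queried on
formulas of length at most $p_0(N)$. Since $S$ is sparse, there is a
polynomial $M=M(N)$ such that $|S_0|\le M$ and every such formula has
at most $M$ non-zero coefficients, each of absolute value at most $M$.
The lister knows $M$ but not $S_0$. If $D$ describes $z$, then
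by~\eqref{eq-psi}, for all $i\le m$ and $r\in\F^i$,
\begin{equation}\label{eq-margin}
-(-1)^{\langle r,z_{1:i}\rangle}\sum_{y\in S_0}c_y(\psi_r)\ge1 .
\end{equation}

Put $\varepsilon=1/(2M^4)$. For each $i\le m$ we need a multiset
$E_i\subset\F^i$ of polynomial size such that
\begin{equation}\label{eq-bias}
\bigl|\E_{r\in E_i}(-1)^{\langle r,x\rangle}\bigr|\le\varepsilon
\quad\text{for all non-zero }x\in\F^i,
\end{equation}
where $\E$ denotes the average. We use the construction
from~\cite{aghp}. Take the smallest $e$ with $2^e\ge m/\varepsilon$,
and identify the field with $2^e$ elements with $\F^e$. For each pair
$\alpha,\beta$ of its elements include in $E_i$ the vector
$$
r=\bigl(\langle1,\beta\rangle,\langle\alpha,\beta\rangle,\dots,
\langle\alpha^{i-1},\beta\rangle\bigr).
$$
Then $\langle r,x\rangle=\langle P_x(\alpha),\beta\rangle$, where
$P_x(\alpha)=x_1+x_2\alpha+\dots+x_i\alpha^{i-1}$. The average
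in~\eqref{eq-bias} equals the fraction of $\alpha$ with
$P_x(\alpha)=0$, which is at most $m/2^e\le\varepsilon$. The multiset
$E_i$ is computable in polynomial time.

Say that an index $y$ \emph{supports} a string $x$ of length $i$ if
$$
\bigl|\E_{r\in E_i}(-1)^{\langle r,x\rangle}c_y(\psi_r)\bigr|\ge1/M .
$$
Let $T$ be the set of strings of lengths $1,\dots,m$ that are supported
by at least one index. It has three properties.

(1) \emph{If $D$ describes $z$, then all non-empty prefixes of $z$ are
in $T$.} Average~\eqref{eq-margin} over $r\in E_i$. The result is a sum
of at most $M$ terms, so one of them is at least $1/M$.

(2) \emph{Membership in $T$ is decidable in time polynomial in $N$.} An
index that supports a string of length $i$ has a non-zero coefficient
in some $\psi_r$ with $r\in E_i$. There are at most $M|E_i|$ such
indices. We find them by running the reduction, and test each of them.

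(3) \emph{The width of $T$ is polynomial in $N$.} Suppose that $y$
supports $w$ strings of length $i$. For each of these strings $x$ let
$\sigma_x=\pm1$ be the sign of the corresponding average. By the
Cauchy--Schwarz inequality and~\eqref{eq-bias},
$$
\frac wM\le
\E_{r\in E_i}\Bigl[c_y(\psi_r)\sum_x\sigma_x(-1)^{\langle r,x\rangle}\Bigr]
\le M\sqrt{w+\varepsilon w^2}.
$$
Thus $w^2/M^4\le w+w^2/(2M^4)$, that is, $w\le2M^4$. So $T$ has at most
$2M^5|E_i|$ strings of length $i$.

The lister starts with the empty string and, $m$ times in a row,
replaces the current strings by those of their children that belong to
$T$. By (2) and (3) this takes polynomial time. By (1) the final list
contains the string described by $D$, if there is one.
\end{proof}

\begin{remark}
The linear form in~\eqref{eq-thr} may be replaced by a polynomial of
any constant degree $d$ with unary coefficients. Indeed, each monomial
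is a single query to the set of all tuples of at most $d$ elements of
$S$, and this set is sparse as well. Hence Theorem~\ref{th-sparse} also
includes the theorem of Ogiwara and Watanabe~\cite{ow} on reductions
with a bounded number of queries.
\end{remark}

We finish with two further consequences. The first says that one
additional query always helps, as long as the number of queries is
logarithmic. Under the assumption $\PP\ne\NP$ this was known for up to
$(1-\varepsilon)\log_2n$ queries (see~\cite{krentel,beigel}).

The second concerns Kolmogorov complexity. Fix an efficient universal
machine. Let $C^t(x|y)$ be the minimal length of a program that prints
$x$ on input $y$ within $t$ steps. Let $\CND^t(x|y)$ be the minimal
length of a non-deterministic program that, given $y$ and limited to
$t$ steps, accepts $x$ and no other string of the same length. Buhrman,
Fortnow and Laplante~\cite{bfl} introduced this kind of complexity and
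related the gap between the two measures to hypothesis (d).

\begin{theorem}\label{th-more}
\textup{(1)} Let $k(n)=O(\log n)$ be admissible. If $\PP\ne\NP$, then
some function computable in polynomial time with $k(n)+1$ parallel
queries to $\SAT$ is not computable in polynomial time with $k(n)$
adaptive queries to any oracle.

\textup{(2)} $\PP=\NP$ if and only if for every polynomial $t$ there is
a polynomial $q$ such that
$$
C^{q(n)}(x|y)\le\CND^{t(n)}(x|y)+O(\log n)
$$
for all $x,y$, where $n=l(x)+l(y)+2$.
\end{theorem}

\begin{proof}
(1) Cut an input of length $n$ into $k(n)+1$ blocks of length
$\lfloor n/(k(n)+1)\rfloor$, ignoring the remainder. Let the function
report, for each block, whether it has the form $\varphi10\dots0$ with
$\varphi\in\SAT$. This takes $k(n)+1$ parallel queries. Suppose that
$k(n)$ adaptive queries to some oracle suffice. Trying all sequences of
answers, we get at most $2^{k(n)}$ candidates for the value, and so we
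can exclude one string of $k(n)+1$ bits. For a suitable constant $c$
and every $s$, formulas of length at most $s$ fit into the blocks when
$n=(s+c)^2$. Hence SAT is $k'$-comparable for
$k'(s)=k((s+c)^2)+1=O(\log s)$, and $\PP=\NP$ by
Theorem~\ref{th-main}.

(2) If a circuit $D$ describes $z$, then $l(z)\le l(D)$ and
$\CND^{t(n)}(z|D)=O(1)$ for a fixed polynomial $t$. If the inequality
holds, we get a polynomial time lister by running all programs of
length $O(\log l(D))$ on input $D$ for polynomially many steps. By
Lemma~\ref{l-hull}, $\PP=\NP$.

Conversely, assume that $\PP=\NP$. If $\CND^{t(n)}(x|y)\ge l(x)$, use a
program that prints $x$ literally. Otherwise take a shortest
non-deterministic program for $x$ and add to it the number $l(x)$, at a
cost of $O(\log n)$ bits. Whether this program accepts some string of
length $l(x)$ with a given prefix within $t(n)$ steps is an NP
question. So $x$ can be recovered bit by bit in polynomial time.
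\end{proof}

\end{document}
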